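# Fibrewise Symplectic Flops and Ruan Cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a flop of projective manifolds which is holomorphic symplectic along its fibres is a symplectic deformation equivalence. Away from its exceptional locus it agrees with a diffeomorphism under which the segment joining the two Kähler forms consists of symplectic forms. No global holomorphic 2-form or complex deformation is assumed, and the exceptional locus may be singular. For these flops we deduce Wang's conjecture with integer coefficients, Ruan's quantum minimal model conjecture in all genera, and his cohomological minimal model conjecture. We also prove a local form of Huybrechts' theorem: a K-equivalence is a symplectic deformation equivalence as soon as its exceptional locus has a holomorphic symplectic neighbourhood.

**2020 AMS Classification:** Primary 14N35, Secondary 14E05, 53D45.

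## 1 Introduction

Ruan's **quantum naturality problem** asks which transformations preserve quantum cohomology. The main candidates come from birational geometry. A birational map $\pi:X\dashrightarrow X'$ of projective manifolds is a **K-equivalence** if $K_X$ and $K_{X'}$ have the same pull-back to a common resolution. Three conjectures [W, R] describe what such a map should preserve.

**Wang's conjecture:** The graph closure $\overline\Gamma_\pi$, corrected by cycles with positive dimensional fibres over $X$ or $X'$, is an isomorphism of Chow motives.

**Quantum Minimal Model Conjecture:** $X$ and $X'$ have isomorphic quantum cohomology.

**Cohomological Minimal Model Conjecture:** $X$ and $X'$ have isomorphic Ruan cohomology (see Section 2).

An ordinary flop can change the cup product, and it preserves quantum cohomology only after analytic continuation [LR, LLW]. Mukai flops behave differently. Hu and Zhang [HZ] showed that the Mukai flop of a projective space preserves the cohomology ring and has no quantum corrections. For Mukai flops over a smooth base, Lee, Lin and Wang [LLW] showed that $X$ and $X'$ are diffeomorphic and have the same Gromov–Witten theory. Fu and Wang [FW] studied certain stratified Mukai flops. All these arguments use an explicit description of the exceptional locus.

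Huybrechts [Huy] needs no such description. He shows that birational projective irreducible symplectic manifolds become isomorphic after a small complex deformation. Kaledin [K1] and Namikawa [N] obtained analogues for symplectic resolutions of affine varieties, under additional hypotheses. These methods deform the whole manifold. They do not apply when symplectic forms exist only near the exceptional fibres, since the resulting local deformations need not fit together.

In this paper we show that they do fit together as almost complex deformations. For threefolds, where flops have isolated fibres, such perturbations were used by Wilson [Wi] and Li–Ruan [LR]. The problem of finding higher dimensional versions is raised in the introduction of [LLW].

By a **flop** we mean a diagram
$$X\xrightarrow{\ f\ }Y\xleftarrow{\ f'\ }X',\qquad \pi=f'^{-1}f,$$
where $X,X'$ are complex projective manifolds of dimension $n$, the variety $Y$ is normal and projective with $K_Y$ Cartier, and $f,f'$ are small birational morphisms. Let $\Sigma\subset Y$ be the set over which $f$ or $f'$ is not an isomorphism. For $U\subset Y$ we write $X_U=f^{-1}(U)$ and $X'_U=f'^{-1}(U)$. Neighbourhoods are taken in the classical topology.

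Let $\nu\in\{0,1\}$ be the parity of $n$. We call a 1-form **basic** if, locally over $Y\times\mathbf C^\nu$, it is a finite sum $\sum a_j\,db_j$ with $a_j,b_j$ holomorphic functions pulled back from $Y\times\mathbf C^\nu$.

**Definition:** The flop is **fibrewise symplectic** if $\Sigma$ is covered by open sets $U_\alpha$, and there are holomorphic symplectic forms $\sigma_\alpha$ on $X_{U_\alpha}\times\mathbf C^\nu$, such that

- each $\sigma_\alpha$ is invariant under translations of $\mathbf C^\nu$;
- each $\sigma_\alpha-\sigma_\beta$ is, locally over $Y\times\mathbf C^\nu$, the differential of a basic 1-form.

This holds, for example, if some closed holomorphic 2-form near $f^{-1}(\Sigma)$ has no nonzero vector of $\ker df$ in its kernel. The class contains Mukai flops over any base, all flops of hyperkähler manifolds, their products with arbitrary projective manifolds, and their general hyperplane sections (Section 2).

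Our main theorem is the following.

**Theorem A:** *Let $\pi$ be a fibrewise symplectic flop. Let $\omega,\omega'$ be Kähler forms on $X,X'$, and let $U$ be any neighbourhood of $\Sigma$. There is a diffeomorphism $\Phi:X\to X'$, equal to $\pi$ outside $X_U$, with the following properties.*

1. *The form $(1-s)\omega+s\Phi^*\omega'$ is symplectic for all $0\le s\le1$.*
2. *$\Phi_*$ is induced by an algebraic cycle $T=\overline\Gamma_\pi+\sum m_iT_i$, where $m_i\in\mathbf Z$ and each $T_i$ has positive dimensional fibres over both factors. This cycle is an isomorphism of integral Chow motives, whose inverse is its transpose.*
3. *$\Phi$ identifies the Gromov–Witten invariants of $X$ and $X'$ in every genus.*
4. *The quantum corrections of $X$ and $X'$ vanish, and their Ruan cohomology rings are isomorphic.*

The next result does not assume a common contraction.

**Theorem B:** *Let $\pi:X\dashrightarrow X'$ be a K-equivalence of projective manifolds, and let $Z\subset X$ be the set where $\pi$ is not a local isomorphism. Suppose that an open neighbourhood $N$ of $Z$ carries a holomorphic symplectic form. Then there is a diffeomorphism $\Phi:X\to X'$, equal to $\pi$ outside $N$, under which the Kähler forms of $X$ and $X'$ are joined by paths of symplectic forms. It satisfies (2) and (3) of Theorem A.*

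We do not settle the three conjectures for arbitrary K-equivalences. Ordinary flops show that the conclusions above cannot hold in that generality.

In Section 3 we study Kaledin's twistor deformations and show that they do not depend on the chart $\alpha$. In Section 4 we glue them over a Stein neighbourhood of the diagonal in the product of a projective space and its conjugate. This is an analytic version of Jouanolou's trick. In Section 5 we restrict to the diagonal and prove (1). Sections 6 and 7 prove (2)–(4), and Section 8 proves Theorem B.

## 2 Ruan Cohomology and Examples

We recall Ruan's definition [R]. Suppose that the exceptional effective curves of $\pi$ have a basis $A_1,\dots,A_l$ in which their coordinates are nonnegative. Form the series
$$\sum_{a\ne0}\langle\alpha,\beta,\gamma\rangle^X_{0,\,\sum a_iA_i}\;q_1^{a_1}\cdots q_l^{a_l}.\tag{1}$$

**Definition 2.1:** The **Ruan cohomology** $RH^*_\pi(X,\mathbf C)$ is $H^*(X,\mathbf C)$ with the product whose trilinear form is $\int_X\alpha\beta\gamma$ plus the value of (1) at $q_1=\dots=q_l=-1$.

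We now give examples of fibrewise symplectic flops.

**Proposition 2.2:** *Let $\sigma$ be a closed holomorphic 2-form near $f^{-1}(\Sigma)$. Suppose that every fibre over $\Sigma$ contains a point $x$ with $\ker\sigma_x\cap\ker df_x=0$. Then the flop is fibrewise symplectic.*

**Proof:** The radical $R$ of $\sigma_x$ on $T_xX\oplus\mathbf C^\nu$ has even dimension. By hypothesis it injects into $\mathbf C^m\times\mathbf C^\nu$, where $Y\subset\mathbf C^m$ is a local embedding. Choose a constant 2-form $\tau$ on $\mathbf C^m\times\mathbf C^\nu$ which is nondegenerate on $R$. For small $\delta\ne0$, the form $\sigma+\delta\tau$ is nondegenerate at $x$.

Since $K_X=f^*K_Y$, the Pfaffian of this form is pulled back from $Y$. Hence the form is symplectic over a neighbourhood of $f(x)$. Two such forms differ by the differential of a basic form. ∎

**Example 2.3:** The proposition applies to every flop of a projective holomorphic symplectic manifold, such as the stratified Mukai flops of Markman [M]. It also applies to the product of such a flop with any projective manifold.

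A general hyperplane section $H\subset Y$ is transverse to the finitely many symplectic leaves of $Y$ [K3]. The kernel of $\sigma|_{f^{-1}(H)}$ is spanned by the Hamiltonian field of a local equation of $H$, and by transversality $df$ does not kill this field. So the induced flop over $H$ is fibrewise symplectic. Its two sides have odd dimension and are of general type.

**Example 2.4:** Consider a Mukai flop. Here $f$ contracts a $\mathbf P^r$-bundle $Z\to S$, $r\ge2$, with normal bundle $\mathcal N=T^*_{Z/S}$.

By Bott's theorem, $\mathrm{Sym}^k\mathcal N^*\otimes T_Z$ for $k\ge1$ and $\mathrm{Sym}^k\mathcal N^*\otimes\mathcal N$ for $k\ge2$ have no higher direct images on $S$. By the theorem on formal functions, there is locally over $Y$ a vector field which vanishes on $Z$ and has the identity as its normal linear part. Linearizing it identifies $X$, near a fibre, with $\mathcal N\cong T^*\mathbf P^r\times D_\alpha$, where $D_\alpha\subset S$ is a polydisc. Let $\theta_\alpha$ be the Liouville form of the first factor.

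Write $T^*\mathbf P^r=\{(v,\xi):v\ne0,\ \xi(v)=0\}/\mathbf C^*$. Put $A_{ij}=v_i\xi_j$ and $\theta=\sum\xi_i\,dv_i$. The Kähler differentials of the quadric $\xi(v)=0$ are reflexive. So, modulo basic forms, a regular 1-form on $T^*\mathbf P^r$ is $\sum h_i\,dv_i$ with $\sum h_iv_i=0$ on the quadric. Such forms are generated by $\theta$ and the basic forms
$$\xi_k\xi_l(v_i\,dv_j-v_j\,dv_i)=A_{ik}\,dA_{jl}-A_{jk}\,dA_{il}.$$
Moreover $A_{ij}\theta=\sum_kA_{ik}\,dA_{kj}$ is basic.

It follows that $\theta_\beta=u\theta_\alpha+(\text{basic})$ for a function $u$ on $S$. Along $Z$, both $d\theta_\alpha$ and $d\theta_\beta$ induce the tautological pairing of $T_{Z/S}$ with $\mathcal N$. Hence $u=1$. Adding to $d\theta_\alpha$ a constant symplectic form on $D_\alpha\times\mathbf C^\nu$ gives the required forms $\sigma_\alpha$.

## 3 Twistor Deformations

In this section $f$ is fibrewise symplectic, but we assume only that $X'$ is normal, projective and $\mathbf Q$-factorial. Its smoothness will be one of the conclusions.

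The varieties $Y$ and $X'$ have canonical, hence rational, singularities. So $Y$ is Cohen–Macaulay, and $R^if_*\mathcal O=R^if'_*\mathcal O=0$ for $i>0$. Since $f,f'$ are small, $\Sigma$ has codimension at least 3 and its preimages have codimension at least 2. We fix an ample line bundle $L$ on $X$ whose transform on $X'$ is Cartier.

A **deformation** of a complex space means a formal flat deformation over $\mathbf C[[t]]$. Isomorphisms of deformations are required to be the identity modulo $t$.

We use the following facts [Fr, Bi]. The ring of germs of holomorphic functions along a semianalytic Stein compact is Noetherian and excellent. For projective morphisms over such a compact, analytic and algebraic coherent sheaves correspond and have the same cohomology (GAGA).

### 3.1 The construction

We give a Čech version of Kaledin's construction [K2].

Let $M$ be a complex space with a Poisson bracket. Let $\eta\in H^2(M,\mathbf C)$ be represented by a cocycle $c_{ijk}$ on a Stein open cover. The sheaf of Lie algebras $\mathfrak g=t\mathcal O_M[[t]]$ defines a sheaf of groups $G=\exp\mathfrak g$. It acts on $\mathcal O_M[[t]]$ by the Poisson automorphisms $\mathrm{Ad}(e^h)=\exp\{h,\cdot\}$.

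Constants act trivially. Hence a $G$-valued cochain with
$$\gamma_{ij}\gamma_{jk}=e^{tc_{ijk}}\gamma_{ik}\tag{2}$$
glues the trivial deformations of the open sets to a Poisson deformation $\mathfrak M$. We call it a **twistor deformation** of class $\eta$.

For a $\mathbf C$-linear derivation $D$ of the sheaf of Lie algebras $\mathcal O_M$, define $\lambda_D(\gamma)=D-\mathrm{Ad}(\gamma)D\in\mathfrak g$, computed in $\mathfrak g\rtimes\mathbf CD$. Then
$$\lambda_D(\gamma\gamma')=\lambda_D(\gamma)+\mathrm{Ad}(\gamma)\lambda_D(\gamma').$$
Regard $m_{ij}=\lambda_D(\gamma_{ij})$ as a function on $\mathfrak M$ through the $i$-th chart, and let $D_i$ be the operator $D$ in that chart. If $D$ preserves the constants, then (2) gives
$$\delta m=t\,D(c),\qquad D_i-D_j=\{m_{ij},\cdot\}.\tag{3}$$

**Lemma 3.1:** *If $H^2(M,\mathcal O)=0$, a twistor deformation of class $\eta$ exists. If $H^1(M,\mathcal O)=0$, any two are isomorphic, and all functions and Poisson vector fields on $M$ lift to them.*

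**Proof:** Suppose (2) holds modulo $t^k$. The error in order $t^k$ is a 2-cocycle with values in $\mathcal O$. Writing it as a coboundary corrects $\gamma$ to the next order.

For uniqueness, changing $c$ by a coboundary changes $\gamma$ only by central factors. So after refining we may compare two solutions with the same cover and the same $c$. If they agree modulo $t^k$, their difference in order $t^k$ is a 1-cocycle. It is removed by a change $\gamma_{ij}\mapsto e^{t^ka_i}\gamma_{ij}e^{-t^ka_j}$.

Functions lift because $H^1(M,\mathcal O)=0$. If $D$ is a Poisson vector field, then $m$ is a cocycle by (3). Write $m_{ij}=n_j-n_i$ with $n_i\in t\mathcal O_{\mathfrak M}$. The fields $D_i+\{n_i,\cdot\}$ glue to a lift of $D$. ∎

We will use the following remark twice. Let $\Delta\subset\mathbf C$ be a simply connected domain with coordinate $s$, and suppose that $s$ and $\partial_s$ lift to a deformation of $M\times\Delta$. Multiplying the lifted field by a unit, we may assume that it sends the lift of $s$ to 1. Integrating it order by order in $t$ shows that the deformation is the product of $\Delta$ with any of its slices $s=\text{const}$.

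### 3.2 Independence of the symplectic form

In 3.2 and 3.3 we assume that $n$ is even. The arguments are local on $Y$, so for odd $n$ they apply to the product of the diagram with $\mathbf C$. All twistor deformations have class $c_1(L)$.

**Lemma 3.2:** *Let $\sigma^0,\sigma^1$ be symplectic forms on $X_U$ with $\sigma^1-\sigma^0=d\lambda$, where $\lambda$ is basic. Then their twistor deformations are isomorphic over a neighbourhood of each $y\in U$.*

**Proof:** Put $\sigma^s=\sigma^0+s\,d\lambda$. The ratio of the Pfaffians of $\sigma^s$ and $\sigma^0$ is a function on $U\times\mathbf C$, polynomial in $s$. Choose a bounded simply connected domain $\Delta\ni0,1$ whose closure avoids its zeros at $y$. Shrink $U$ so that it is Stein, $\lambda=\sum a_j\,db_j$ on $X_U$, and $\sigma^s$ is symplectic for all $s\in\Delta$.

Then $X_U\times\Delta$ is a Poisson manifold with $s$ central. The slices $s=0$ and $s=1$ of its twistor deformation are the two deformations to be compared.

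Define the vertical field $v$ by $\iota_v\sigma^s=\lambda$. By Cartan's formula, $\partial_s-v$ is a Poisson vector field, so it lifts by Lemma 3.1. The field $v=\pm\sum a_j\{b_j,\cdot\}$ also lifts, because the functions $a_j,b_j$ and the bracket do. Hence $\partial_s$ lifts, and the slices are isomorphic. ∎

### 3.3 The generic fibre

Let $\sigma$ be a symplectic form on $X_U$ and let $y\in U$. We shrink $U$ around $y$ when necessary, keeping it Stein.

**Lemma 3.3:** *After shrinking $U$, the form $\sigma$ has a holomorphic primitive.*

**Proof:** Put $F=f^{-1}(y)$. By the exponential sequence, every class in $H^2(F,\mathbf Z)$ is the Chern class of a line bundle. A numerically trivial line bundle on a projective scheme has torsion Chern class. So a class in $H^2(F,\mathbf C)$ vanishes if it vanishes on all complex curves in $F$. This applies to $[\sigma]$.

Thus $[\sigma]=0$ in $H^2(X_U,\mathbf C)$ after shrinking. The obstruction to a holomorphic primitive lies in $H^1(X_U,\Omega^1_{\rm closed})$. This group injects into $H^2(X_U,\mathbf C)$, because $H^1(X_U,\mathcal O)=0$. ∎

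Let $\mathfrak X$ be the twistor deformation of $X_U$. The Poisson bracket extends to the normal space $X'_U$. Let $\mathfrak X'$ be its twistor deformation, for the transform of $L$. By depth, $H^1(U\setminus\Sigma,\mathcal O)=0$. So Lemma 3.1 identifies $\mathfrak X$ and $\mathfrak X'$ over $U\setminus\Sigma$. By Hartogs' theorem, $f_*\mathcal O_{\mathfrak X}=f'_*\mathcal O_{\mathfrak X'}$. This sheaf is a deformation of $\mathcal O_U$, since $R^1f_*\mathcal O=0$.

**Lemma 3.4:** *The bundle $L$ extends to a line bundle on $\mathfrak X$ whose Atiyah class, relative to $\mathbf C[[t]]$, is killed by $t$.*

**Proof:** Take the cocycle $c$ to be integral. The Čech complex of $\mathcal O_{\mathfrak X}$ is exact in positive degrees, so $c=\delta k$ for a 1-cochain $k$. The functions $\exp(2\pi\sqrt{-1}\,k_{ij})$ define an extension of $L$. Its Atiyah class is a constant multiple of $[dk_{ij}]$.

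By Lemma 3.3 there is a vector field $E$ on $X_U$ with $\mathrm{Lie}_E\sigma=\sigma$. Then
$$E\{u,v\}=\{Eu,v\}+\{u,Ev\}-\{u,v\},$$
so $D=E-1$ is a derivation of the Poisson bracket. For this $D$, formula (3) reads
$$\delta m=-tc,\qquad E_i-E_j=\{m_{ij},\cdot\}.$$
The first equation shows that $m+tk$ is a cocycle, hence a coboundary. Contracting the second with the relative symplectic form of $\mathfrak X$ shows that $[dm_{ij}]=0$. Therefore $t[dk_{ij}]=0$. ∎

The smoothness argument in the next proof follows Namikawa [N].

**Proposition 3.5:** *The space $X'$ is smooth. After shrinking $U$, there is an integer $e$ with the following properties. Let $\mathcal F$ be the relative tangent or cotangent sheaf of $\mathfrak X$. Then for all $k$,*

(a) *$t^e$ kills $R^1f_*(\mathcal F/t^k)$;*

(b) *the image of $f_*(\mathcal F/t^l)\to f_*(\mathcal F/t^k)$ is independent of $l\ge k+e$.*

*The same holds for $\mathfrak X'$.*

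**Proof:** Let $K\subset U$ be cut out by a small closed ball around $y$, and put
$$R=\varprojlim_k\Gamma\bigl(K,f_*(\mathcal O_{\mathfrak X}/t^k)\bigr).$$
This ring is $t$-adically complete and is a quotient of a regular ring. Relatively ample line bundles extend to $\mathfrak X$ and $\mathfrak X'$. By GAGA and Grothendieck's existence theorem, they come from projective $R$-schemes $\mathcal Z$ and $\mathcal Z'$, each with ring of global functions $R$. Every nonempty closed subset of these schemes meets $t=0$. Hence $\mathcal Z$ is regular and $\mathcal Z'$ is normal.

By Lemma 3.4 and the theorem on formal functions, $t$ kills the Atiyah class of an ample bundle in $H^1(\mathcal Z,\Omega^1_{\mathcal Z/R})$. Restrict this class to the normalization of a curve in a fibre of $\mathcal Z\to\operatorname{Spec}R$. We find that $t$ times a positive integer vanishes in the residue field. So there is no such curve over $t\ne0$, and
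$$\mathcal Z[1/t]\cong\operatorname{Spec}R[1/t].$$
In particular, $R[1/t]$ is regular.

The exceptional locus of $\mathcal Z'\to\operatorname{Spec}R$ has codimension at least 2, because this is true on the divisor $t=0$. A small projective birational morphism from a normal scheme to a regular scheme is an isomorphism. Hence also $\mathcal Z'[1/t]\cong\operatorname{Spec}R[1/t]$.

Suppose that $X'$ is singular at a point over $y$. The ideal $J$ of its reduced singular locus is preserved by all derivations, hence by the gluing maps of $\mathfrak X'$. It therefore extends to an ideal $\mathcal J$ on $\mathcal Z'$ such that $\mathcal O/\mathcal J$ and $\mathcal J/\mathcal J^2$ have no $t$-torsion and reduce to $\mathcal O/J$ and $J/J^2$.

Let $B$ be the local ring of $\mathcal Z'$ at a generic point of the singular locus of $t=0$, and put $d=\dim B/t$. Then $B/\mathcal J$ is a discrete valuation ring, and $\mathcal J/\mathcal J^2$ is free over it. Its rank is the embedding dimension of $B/t$. Since $t\notin\mathcal J$, the ring $B_{\mathcal J}$ is regular of dimension $d$, so this rank is $d$. Thus $B/t$ is regular, a contradiction.

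Finally, $\mathcal F$ comes from a coherent sheaf on $\mathcal Z$ without $t$-torsion. The modules $H^q(\mathcal Z,\mathcal F)$, $q>0$, are finite over $R$ and vanish after inverting $t$. So they are killed by some $t^{e_0}$. The sequence
$$0\to\mathcal F\xrightarrow{t^k}\mathcal F\to\mathcal F/t^k\to0$$
gives (a) with $e=2e_0$. If a section of $\mathcal F/t^k$ lifts to $\mathcal F/t^{k+e_0}$, its obstruction in $H^1(\mathcal Z,\mathcal F)$ is divisible by $t^{e_0}$, hence zero. This gives (b) over the interior of $K$. The argument for $\mathfrak X'$ is the same. ∎

We now return to arbitrary $n$.

**Corollary 3.6:** *$X'$ is smooth. After refining the cover $\{U_\alpha\}$, there are deformations $\mathfrak X_\alpha$ of $X_{U_\alpha}$ and $\mathfrak X'_\alpha$ of $X'_{U_\alpha}$ which are identified over $U_\alpha\setminus\Sigma$ and satisfy* (a) *and* (b)*. The deformations $\mathfrak X_\alpha$ and $\mathfrak X_\beta$ are isomorphic locally over $U_\alpha\cap U_\beta$.*

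**Proof:** For even $n$ this has been proved. For odd $n$ we obtain such deformations for the product with a small disc in $\mathbf C$. Translation along the disc is a Poisson vector field, so it lifts. By the remark after Lemma 3.1, the deformations are products of the disc with their slices at 0. We take these slices. They inherit (a) and (b), since the relevant sheaves are direct summands of those for the products.

An isomorphism of two such products, composed with the inclusion of one slice and the projection to the other, is the identity modulo $t$. It is therefore an isomorphism of the slices. ∎

## 4 Gluing over a Stein Tube

Embed $Y$ in a projective space. Choose an open subset $P$ of that space such that $U=P\cap Y$ contains $\Sigma$ and lies in $\bigcup U_\alpha$. We may take $U$ arbitrarily small.

Let $\bar P$ be the conjugate complex manifold. The diagonal $\{(p,\bar p)\}\subset P\times\bar P$ has a Stein neighbourhood $W$ by Grauert [G]. Put
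$$\mathcal Y_0=W\cap(U\times\bar P).$$
This is a Stein space. Let $M\subset X\times\bar P$ and $M'\subset X'\times\bar P$ be its preimages, with maps $g,g'$ to $\mathcal Y_0$. We have $H^i(M,\mathcal O)=H^i(M',\mathcal O)=0$ for $i>0$.

### 4.1 Formal gluing

**Lemma 4.1:** *There are deformations $\mathfrak M,\mathfrak M'$ of $M,M'$ over $\bar P$, identified away from $\Sigma\times\bar P$. Locally over $\mathcal Y_0$, they are isomorphic over $\bar P$ to $\mathfrak X_\alpha\times\bar P$ and $\mathfrak X'_\alpha\times\bar P$.*

**Proof:** Properties (a) and (b) persist after taking the product with $\bar P$, by flat base change. Let $\mathcal E\subset g_*T_{M/\bar P}$ be the sheaf of fields which lift to every finite order on $\mathfrak X_\alpha\times\bar P$. It is independent of $\alpha$ by Corollary 3.6.

By (b), the stable images of the sheaves of relative vector fields modulo $t^k$ are coherent, and the maps between them are surjective. Hence $\mathcal E$ is coherent. By Cartan's Theorem B, a section of $\mathcal E$ over a Stein subset of a chart lifts to a formal vector field.

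Choose a sufficiently fine Stein cover $\{W_i\}$ of $\mathcal Y_0$. Over $W_i$ we have a deformation $\mathfrak M_i$ of the stated form, and over $W_i\cap W_j$ an isomorphism $\varphi_{ij}$ over $\bar P$.

Suppose that $\varphi_{ij}\varphi_{jl}\varphi_{li}$ is the identity modulo $t^k$. Its logarithm is $t^k\xi_{ijl}$ for a formal relative vector field $\xi_{ijl}$. The reductions of the $\xi_{ijl}$ modulo $t$ form a 2-cocycle in $\mathcal E$. This is a coboundary, because $\mathcal Y_0$ is Stein. Lift a bounding cochain to formal fields $\xi_{ij}$, and multiply $\varphi_{ij}$ by $\exp(-t^k\xi_{ij})$. The cocycle condition now holds modulo $t^{k+1}$.

The process converges $t$-adically and gives $\mathfrak M$. By Hartogs' theorem the gluing maps extend uniquely to the primed deformations, and they give $\mathfrak M'$. ∎

### 4.2 Convergence

Choose a compact semianalytic neighbourhood $K\subset P$ of $\Sigma$. We identify it with its diagonal image in $W\times\{0\}\subset W\times\mathbf C$, where it is a Stein compact. Points of $W\times\mathbf C$ are written $(p,b,t)$.

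**Proposition 4.2:** *There are a neighbourhood $\Omega\subset W\times\mathbf C$ of $K$, a closed subspace $\mathcal Y\subset\Omega$, and projective maps*
$$\mathcal M\xrightarrow{\ F\ }\mathcal Y\xleftarrow{\ F'\ }\mathcal M'$$
*with the following properties.*

(i) *$\mathcal M$ and $\mathcal M'$ are smooth over $\bar P\times\mathbf C$. At $t=0$ the diagram is $M\to\mathcal Y_0\leftarrow M'$.*

(ii) *$F$ and $F'$ are isomorphisms away from $\{t=0,\ p\in\Sigma\}$.*

(iii) *Locally over $\Omega$, each coordinate field $\partial/\partial b_j$ of $\bar P$ lifts to holomorphic fields on $\mathcal M$ and $\mathcal M'$. These lifts kill $t$, correspond under* (ii)*, and are the product lifts at $t=0$.*

**Proof:** The sheaf $g_*\mathcal O_{\mathfrak M}=g'_*\mathcal O_{\mathfrak M'}$ defines a deformation $\mathfrak Y$ of $\mathcal Y_0$. Since $\mathcal Y_0$ is Stein and $W\to\bar P$ is smooth, the inclusion $\mathcal Y_0\to W$ extends to a map $\mathfrak Y\to W$ over $\bar P$.

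Let $A$ be the ring of germs of holomorphic functions along $K$ in $W\times\mathbf C$, and let $\hat A$ be its $t$-adic completion. The ring $A$ is excellent, and the pair $(A,tA)$ is henselian by the implicit function theorem. So Popescu's approximation theorem [P] applies: a solution in $\hat A$ of a finite system of polynomial equations over $A$ can be approximated modulo any $t^k$ by a solution in $A$.

Replace $L$ by a high power. Then $R^if_*L^d=0$ for $i>0$ and $d\ge0$, and the $\mathcal O_Y$-algebra $\bigoplus f_*L^d$ is generated by global sections $x_0,\dots,x_r$ of $L$. The bundle and these sections lift to $\mathfrak M$. The formal section ring over $K$ is thus a quotient of $\hat A[x_0,\dots,x_r]$ without $t$-torsion.

Choose homogeneous generators $G$ of its ideal, and a homogeneous matrix $H$ generating their relations. Thus $GH=0$, and $H$ modulo $t$ generates the relations of $G$ modulo $t$. Choose $G',H'$ in the same way for $\mathfrak M'$. We take the degree zero members of $G$ and $G'$ to be the same generators $Q$ of the ideal of $\mathfrak Y$.

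The equations $GH=0$ and $G'H'=0$ form a finite polynomial system in the coefficients. Let $e$ be large enough that (a) holds for $\mathfrak M$ and $\mathfrak M'$ near $K$. Fix $k>e$, and approximate the solution modulo $t^k$ by a solution over $A$. Define $\mathcal Y,\mathcal M,\mathcal M'$ by the new $Q,G,G'$. In what follows we shrink $\Omega$ when needed.

All relations modulo $t$ lift, so $\mathcal M$ and $\mathcal M'$ are flat over $\mathbf C$. This proves (i). They agree with $\mathfrak M$ and $\mathfrak M'$ modulo $t^k$.

The map $\mathcal O_{\mathcal Y}\to F_*\mathcal O_{\mathcal M}$ is an isomorphism modulo $t$, and its target has no $t$-torsion. By Nakayama's lemma it is an isomorphism.

Let $\mathcal F$ be the tangent or cotangent sheaf of $\mathcal M$ relative to $\bar P\times\mathbf C$. The sheaf $(R^1F_*\mathcal F)/t^k$ embeds in $R^1F_*(\mathcal F/t^k)$, which is killed by $t^e$. Hence $t^eR^1F_*\mathcal F\subset t^kR^1F_*\mathcal F$, and Nakayama's lemma gives
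$$t^eR^1F_*\mathcal F=0.\tag{4}$$
So the relative Atiyah class of $\mathcal O(1)$ vanishes near each fibre of $F$ with $t\ne0$. Such a fibre contains no curve. The fibres with $t=0$ and $p\notin\Sigma$ are also finite. Since $F_*\mathcal O_{\mathcal M}=\mathcal O_{\mathcal Y}$, this proves (ii) for $F$. The proof for $F'$ is the same.

For (iii), let $\mathcal T$ be the relative tangent sheaf. The lifts of $\partial/\partial b_j$ which kill $t$ and are the product lift modulo $t$ form a torsor under $t\mathcal T$. By Lemma 4.1, such a lift exists modulo $t^k$, locally over $\Omega$. Hence the class of the torsor in $R^1F_*(t\mathcal T)\cong R^1F_*\mathcal T$ is divisible by $t^{k-1}$. It vanishes by (4).

By (ii), $\mathcal M$ and $\mathcal M'$ are isomorphic in codimension one. So the resulting field on $\mathcal M$ extends to $\mathcal M'$. By density it is the product lift at $t=0$ there too. ∎

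## 5 Symplectic Deformation Equivalence

**Theorem 5.1:** *For small $\epsilon>0$ there are diffeomorphisms $\Phi_\epsilon:X\to X'$, equal to $\pi$ outside $X_U$, such that $\omega$ and $\Phi_\epsilon^*\omega'$ tame a common almost complex structure. Any neighbourhood of $X\times_YX'$ contains the graph of $\Phi_\epsilon$ when $\epsilon$ is small enough.*

**Proof:** Choose a smooth function $\rho:P\to[0,1]$ which equals 1 near $\Sigma$ and is supported in the interior of $K$. For small real $\epsilon$ put
$$D_\epsilon=\{(p,\bar p,\epsilon\rho(p))\}\cap\Omega.$$
The maps $F$ and $F'$ are transverse to $D_0$. Indeed, at $t=0$ their differentials hit every vector $(0,w,0)$, as well as a vector with nonzero $t$-component. Also, $F^{-1}(D_0)$ is identified with an open subset of $X$ by $x\mapsto(x,\overline{f(x)},0)$.

By compactness, transversality persists for small $\epsilon$. Outside the support of $\rho$ we have $D_\epsilon=D_0$. So we can glue $F^{-1}(D_\epsilon)$ to $X\setminus f^{-1}(\operatorname{supp}\rho)$. We obtain a smooth family of closed manifolds $X_\epsilon$ with $X_0=X$. In the same way we obtain $X'_\epsilon$.

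By Proposition 4.2(ii), the two families are identified away from $\{\epsilon=0,\ p\in\Sigma\}$. In particular there are diffeomorphisms
$$\Psi_\epsilon:X_\epsilon\to X'_\epsilon\qquad(\epsilon\ne0),$$
and they preserve the coordinate $p$.

We next construct the almost complex structures. Patch the lifts of Proposition 4.2(iii) by a partition of unity on $\Omega$. This gives smooth horizontal distributions on $\mathcal M$ and $\mathcal M'$ which lift $T\bar P$ and lie in $\ker dt$. They correspond to each other, and they are the product distributions at $t=0$.

Over the interior of $\{\rho=1\}$, the function $t$ is constant on $X_\epsilon$. There we project $TX_\epsilon$, along the horizontal distribution, to the complex vector bundle $T_{\mathcal M/\bar P\times\mathbf C}$. For $\epsilon=0$ this projection is the identity of $TX$. So it is an isomorphism for small $\epsilon$, and it defines an almost complex structure $J_\epsilon$. In the same way we define $J'_\epsilon$. The map $\Psi_\epsilon$ carries $J_\epsilon$ to $J'_\epsilon$, because $F'^{-1}F$ is holomorphic over $\bar P\times\mathbf C$ and preserves the distributions.

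Keep $J_\epsilon$ over a smaller neighbourhood of $\Sigma$, and extend it smoothly to the whole family so that $J_0$ is the complex structure of $X$. To do this, first extend it as an endomorphism $I_\epsilon$ by a partition of unity, and then take $I_\epsilon(-I_\epsilon^2)^{-1/2}$ for small $\epsilon$. Away from $\Sigma$ the two families are identified for all $\epsilon$, including $\epsilon=0$. We transport the extension to $X'_\epsilon$ by this identification. Then $J'_\epsilon$ is smooth in $\epsilon$, $J'_0$ is the complex structure of $X'$, and $\Psi_{\epsilon*}J_\epsilon=J'_\epsilon$ for $\epsilon\ne0$.

By Ehresmann's theorem there are smooth trivializations $h_\epsilon:X\to X_\epsilon$ and $h'_\epsilon:X'\to X'_\epsilon$. We take them to be the identity at $\epsilon=0$ and over the complement of $K$. Tameness is an open condition. So for small $\epsilon$, the form $\omega$ tames $h_\epsilon^*J_\epsilon$ and $\omega'$ tames $h_\epsilon'^*J'_\epsilon$. Put
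$$\Phi_\epsilon=h_\epsilon'^{-1}\circ\Psi_\epsilon\circ h_\epsilon.$$
Both $\omega$ and $\Phi_\epsilon^*\omega'$ tame $h_\epsilon^*J_\epsilon$.

Finally, $p\circ h_\epsilon\to f$ and $p\circ h'_\epsilon\to f'$ uniformly as $\epsilon\to0$. Since $\Psi_\epsilon$ preserves $p$, the assertion on graphs follows. ∎

A convex combination of closed forms which tame the same almost complex structure is symplectic. This proves Theorem A(1), with $\Phi=\Phi_\epsilon$.

## 6 Isomorphism of Ordinary Cohomology and Chow Motives

The map $\Phi^*$ is an isomorphism of integral cohomology rings, and by Theorem 5.1 it preserves Chern classes. We now show that it is algebraic.

**Theorem 6.1:** *For small $\epsilon>0$, the map $\Phi=\Phi_\epsilon$ satisfies Theorem A(2).*

**Proof:** Put $G=X\times_YX'$, $G_1=X\times_YX$ and $G_2=X'\times_YX'$. We first recall why these sets have dimension $n$; this is the semismallness of symplectic resolutions [K3].

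The form $\sigma_\alpha$ extends to a symplectic form on the primed side by Hartogs' theorem. Both forms come from one reflexive form on $U_\alpha\times\mathbf C^\nu$. Pull-back of reflexive forms is functorial for complex spaces with rational singularities [KS]. Hence each fibre product over $U_\alpha\times\mathbf C^\nu$ is isotropic for the difference of the two forms. Its dimension is therefore at most $n+\nu$.

It follows that $H_{2n}(G,\mathbf Z)=CH_n(G)$ is the free group on the $n$-dimensional components of $G$. The same holds for $G_1$ and $G_2$.

Choose open neighbourhoods $O_1,O_2$ which retract onto $G_1,G_2$. Then choose a compact neighbourhood $O$ which deformation retracts onto $G$. We take $O$ so small that the composite relations $O^t\circ O$ and $O\circ O^t$ lie in $O_1$ and $O_2$.

For small $\epsilon$ the graph of $\Phi$ lies in $O$. Its class in $H_{2n}(O,\mathbf Z)=CH_n(G)$ is an algebraic cycle $T$, which induces $\Phi_*$. Every component of $G$ other than $\overline\Gamma_\pi$ lies over $\Sigma$. So those of dimension $n$ have positive dimensional fibres over both factors. The coefficient of $\overline\Gamma_\pi$ in $T$ is $\deg\Phi=1$.

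Composition of correspondences is defined in homology with supports, and it is compatible with refined intersection of cycles [F, Chapter 19]. The graphs of $\Phi$ and $\Phi^{-1}$ compose to the diagonal. Hence the class $T^t\circ T\in CH_n(G_1)$ has the same image in $H_{2n}(O_1,\mathbf Z)$ as $\Delta_X$. Since $O_1$ retracts onto $G_1$, the map $CH_n(G_1)\to H_{2n}(O_1,\mathbf Z)$ is injective. Thus $T^t\circ T=\Delta_X$. In the same way $T\circ T^t=\Delta_{X'}$. ∎

The form of $T$ shows that $\Phi^*$ sends the class of a divisor to the class of its birational transform.

## 7 Isomorphism of Quantum and Ruan Cohomology

Algebraic Gromov–Witten invariants agree with the symplectic ones [LT, S], and the latter are constant along paths of symplectic forms. So Theorem 5.1 gives the following.

**Theorem 7.1:** *For all genera $g$, all $\beta\in H_2(X,\mathbf Z)$ and all $\alpha_i\in H^*(X',\mathbf Q)$,*
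$$\langle\Phi^*\alpha_1,\dots,\Phi^*\alpha_m\rangle^X_{g,\beta}=\langle\alpha_1,\dots,\alpha_m\rangle^{X'}_{g,\Phi_*\beta}.$$

No analytic continuation occurs in this identity. It proves Theorem A(3).

**Theorem 7.2:** *All Gromov–Witten invariants of $X$ in nonzero effective classes contracted by $f$ vanish. The same holds for $X'$. Hence*
$$RH^*_\pi(X,\mathbf C)=H^*(X,\mathbf C)\cong H^*(X',\mathbf C)=RH^*_{\pi^{-1}}(X',\mathbf C).$$

**Proof:** Choose an effective divisor $B$ which is linearly equivalent to $-L$ over $Y$. For small rational $\delta>0$, the klt pair $(X,\delta B)$ has a $\mathbf Q$-factorial minimal model $X^+$ over $Y$ by [BCHM]. It is small over $Y$, and the transform of $-L$ is nef over $Y$.

By Corollary 3.6, $X^+$ is smooth. Apply Theorem 7.1 to $X\dashrightarrow X^+$, with diffeomorphism $\Phi^+$. Let $\beta\ne0$ be effective and contracted by $f$. Then $\Phi^+_*\beta$ has degree zero on an ample class of $Y$, and negative degree on the transform of $-L$. So it is not effective, and the invariants of class $\beta$ vanish.

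The forms $\sigma_\alpha$ extend to $X'$, so the same argument applies there. Thus the series (1) is zero on both sides, and $\Phi^*$ gives the isomorphism. ∎

This completes the proof of Theorem A.

**Corollary 7.3:** *Wang's conjecture, the quantum minimal model conjecture and the cohomological minimal model conjecture hold for fibrewise symplectic flops.*

## 8 K-equivalences with a Symplectic Neighbourhood

We keep the notation of Theorem B and put $V=X\setminus Z$. A K-equivalence is an isomorphism in codimension one.

By a **model** we mean a projective manifold $X_i$ which contains $V$ with complement $Z_i$ of codimension at least 2. The complement $N_i$ in $X_i$ of the compact set $X\setminus N$ is an open neighbourhood of $Z_i$. By Hartogs' theorem, the given form extends to a symplectic form on $N_i$. In particular, $K_{X_i}$ has degree zero on curves in $Z_i$.

**Proposition 8.1:** *There is a finite sequence of models $X=X_0,X_1,\dots,X_l=X'$ such that each $X_i\dashrightarrow X_{i+1}$ is a fibrewise symplectic flop whose contractions are isomorphisms on $V$.*

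**Proof:** We adapt Kawamata's argument for minimal models [Ka]. Let $A$ and $A'$ be very ample on $X$ and $X'$. We use the same letters for their transforms, and put $D_u=A+uA'$ for $u\ge0$.

Choose $m$ such that $mA\pm K_X$ are base point free on $X$. On any model, a curve $C$ which meets $V$ satisfies
$$A\cdot C>0,\qquad A'\cdot C\ge0,\qquad |K\cdot C|\le mA\cdot C.$$
All other curves have $K\cdot C=0$. Therefore
$$D_u\text{ nef}\ \Longrightarrow\ mD_u\pm K\text{ nef}.\tag{5}$$

Choose a positive integer $q$ and an effective $\mathbf Q$-divisor $B\sim_{\mathbf Q}A'/q$ with $(X,B)$ klt. Suppose we have reached a model $X_i$ such that $(X_i,B)$ is klt and some $D_u$ is nef.

If a divisor is nef on $X_i$ and ample on $X'$, then $X_i\dashrightarrow X'$ is a morphism by the negativity lemma. It is small and $X'$ is smooth, so it is an isomorphism. Thus, as long as $X_i\ne X'$, there is a largest $u=u_i$ for which $D_u$ is nef on $X_i$. These numbers are bounded independently of $i$.

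We claim that some extremal ray $R$ satisfies $D_{u_i}\cdot R=0$ and $A'\cdot R<0$. Since $B$ is big, there are only finitely many $(K+B)$-negative extremal rays. On the part of the cone of curves where $K+B\ge0$, formula (5) gives $A'\ge-qK\ge-qmD_{u_i}$. If the claim were false, the cone theorem would show that $D_{u_i}+\delta A'$ is nef for small $\delta>0$. This contradicts the choice of $u_i$.

By (5), $K\cdot R=0$. By the bound on lengths of extremal rays [KM, Theorem 3.7], $R$ contains a curve $C$ with $0<-A'\cdot C\le2nq$. Hence
$$u_i=\frac{A\cdot C}{-A'\cdot C}\in\frac1{(2nq)!}\,\mathbf Z.\tag{6}$$

The divisor $(m+1)D_{u_i}-K$ is nef and big. By the base point free theorem, $D_{u_i}$ defines a contraction $f:X_i\to Y$. It contracts only curves in $Z_i$, so it is small and is an isomorphism on $V$. The set $f(N_i)$ is open, with preimage $N_i$. The symplectic form on $N_i$ shows that $K_Y$ is Cartier and that $f$ is fibrewise symplectic.

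Let $X_{i+1}$ be a $\mathbf Q$-factorial minimal model of $(X_i,B)$ over $Y$, which exists by [BCHM]. It is small over $Y$, and it is smooth by Corollary 3.6. The pair $(X_{i+1},B)$ is klt, $D_{u_i}$ is nef on it, and $A'$ is nef over $Y$.

If $X_{i+1}\ne X'$, the claim applied to $X_{i+1}$ gives $u_{i+1}>u_i$. By (6) and boundedness, the process ends. ∎

**Proof of Theorem B:** Apply Theorem A to each step of Proposition 8.1, with the neighbourhood $f(N_i)$. Compose the diffeomorphisms, and concatenate the paths of symplectic forms. The composite of the correspondences is an isomorphism of integral Chow motives, whose inverse is its transpose. It is represented by $\overline\Gamma_\pi$ plus an $n$-dimensional cycle supported on $Z\times(X'\setminus V)$. This gives (2), and (3) follows from Theorem 7.1. ∎
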